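\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{thmmain}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Ancient mean curvature flows that fill out the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ancient solutions of the mean curvature flow on the unit sphere $\sphere^{n+1}$ without assuming convexity. For every $n\ge1$ we construct an ancient solution, consisting of smoothly embedded $n$-spheres, that becomes dense in $\sphere^{n+1}$ as $t\to-\infty$. For $n=1$ this proves a conjecture of Huisken. The construction rests on a sharp gradient estimate for twisted equators. On $\sphere^2$ we also show that the length of a non-round embedded ancient solution grows at least linearly backwards in time, and that there is an infinite-dimensional family of solutions with linear growth.
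\end{abstract}
\maketitle

Let $M_t=F(M^n,t)$, $n\ge1$, be closed hypersurfaces smoothly embedded in $\sphere^{n+1}$, with unit normal $\nu$ and mean curvature $H=\dv\nu$. They move by mean curvature flow if
\[(\partial_tF)^{\perp}=-H\nu,\]
and the solution is ancient if it exists for all sufficiently negative times. By the work of Huisken and Sinestrari \cite{HS}, Bryan and Louie \cite{BL}, and Bryan and Ivaki \cite{BI}, a convex ancient solution is an equator or a shrinking geodesic sphere. For $n=1$, Choi and Mantoulidis \cite[Corollary 1.3]{CM} reached the same conclusion with convexity replaced by a bound on the length. Directly after that corollary they record a conjecture of Huisken: without such a bound, there are ancient solutions that fill out $\sphere^2$ as $t\to-\infty$. We prove this conjecture and its analogue in every dimension.

\begin{thmmain}[Ancient solutions filling out the sphere]
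For every $n\geq1$ there is a smooth solution $M_t$, $t\in\RR$, of the mean curvature flow, consisting of embedded $n$-spheres in $\sphere^{n+1}$, such that
\begin{enumerate}
\item $M_t\to\sphere^{n+1}$ in the Hausdorff distance as $t\to-\infty$;
\item $C^{-1}e^{-nt}\le|M_t|\le Ce^{-nt}$ for $t\le0$, where $|M_t|$ is the area and $C=C(n)$;
\item $M_t$ converges smoothly to an equator as $t\to\infty$.
\end{enumerate}
\end{thmmain}

So in no dimension can convexity in the classification be traded for a topological hypothesis as strong as being an embedded sphere. In particular, Almgren's theorem \cite{Alm} that minimal two-spheres in $\sphere^3$ are equators does not extend to ancient solutions, not even in the form of an area bound.

To describe the solutions, write $\sphere^{n+1}=\{(w,z)\in\mathbb{C}\times\RR^n:|w|^2+|z|^2=1\}$. We twist the equator $\sphere^n=\{w\in\RR\}$ through an angle $\theta$ that depends only on $z$:
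\[M[\theta]=\{(re^{i\theta(z)},z):(r,z)\in\sphere^n\}.\]
These hypersurfaces can have arbitrarily large area and curvature, yet they never develop singularities.

\begin{thmmain}[Gradient estimate]
The mean curvature flow starting from a twisted equator exists for all time, consists of twisted equators $M[\theta(\cdot,t)]$, and converges smoothly to an equator. Along the flow,
\[e^{nt}\max_{\sphere^n}|\nabla\theta(\cdot,t)|\quad\text{is non-increasing.}\]
\end{thmmain}

As with the extra term in the Harnack inequality of \cite{BI}, the factor $e^{nt}$ comes from the curvature of the ambient space. It shows that a non-stationary ancient twisted equator must wind up at least at the rate $e^{-nt}$. The solution in the first theorem attains this rate, so the exponent is sharp: it has $\theta\sim e^{-nt}z_n$ as $t\to-\infty$. The level sets of $e^{-nt}z_n$ are an equator and the geodesic spheres shrinking away from it. Thus the convex ancient solutions reappear as the leaves along which $M_t$ spirals.

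For curves we can also locate the growth rate at which rigidity ends.

\begin{thmmain}[Ancient solutions on the two-sphere]
There is $\delta>0$ such that every closed, embedded ancient solution $\Gamma_t$ on $\sphere^2$, other than an equator or a shrinking circle, satisfies
\[\liminf_{t\to-\infty}|\Gamma_t|/|t|\geq\delta.\]
On the other hand, every non-zero finite Borel measure on $(0,10^{-4}]$ gives rise to such a solution with $|\Gamma_t|=O(|t|)$. Solutions coming from different measures are not related by an isometry and a time translation.
\end{thmmain}

The Hopf fibration has geodesic fibres, so after rescaling these curves, and the curve of the first theorem, lift to ancient solutions on $\sphere^3$ by embedded Hopf tori \cite{Pin}. We do not obtain a classification of all embedded ancient solutions, and we prove uniqueness of the filling solution only in the restricted sense of Proposition \ref{prop:ancient}.

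Let us place these results among earlier work. The rigidity of convex ancient solutions on the sphere persists for many fully non-linear speeds \cite{BIS}. Non-convex ancient solutions in closed manifolds were obtained in \cite{CM} from the unstable directions of a closed minimal submanifold; see \cite{MP} for related Euclidean examples. The solutions of \cite{CM} have bounded area, and we know of no earlier closed, embedded ancient solution on a round sphere with unbounded area. The closest result is that of Zhang, Olson, Khan and Angenent \cite{ZOKA}, who built a closed ancient curve in the plane out of the rotating yin-yang spiral \cite{Alt}. Rotating solitons on $\sphere^2$ that spiral towards an equator are described in \cite{RT}; they are not closed.

Several of our tools have precedents. Away from $\{w=0\}$ a twisted equator consists of two graphs in a warped product, a setting studied in \cite{BM}. That steep graphs approximate the level set flow goes back to Evans and Spruck \cite{ES}. For $n=2$ our picture is modelled on the double spiral staircases of Colding and Minicozzi \cite{CoMi}. Superposing exponential solutions by means of a measure is the method of Hamel and Nadirashvili \cite{HN} for the Fisher--KPP equation.

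\section{Preliminaries}

The equation for $\theta$ has a singular coefficient at $w=0$. We remove the singularity by adding dimensions, as is common in equivariant problems. Write
\[\sphere^{n+2}=\{(\xi,z)\in\RR^3\times\RR^n:|\xi|^2+|z|^2=1\},\qquad\rho=|\xi|,\qquad y=z_n,\]
and identify $\sphere^n$ with $\{\xi=(r,0,0)\}$. Note that $\rho^2$ is smooth.

\begin{definition}
A \emph{twist function} is a smooth function $\theta$ on $\sphere^{n+2}$ that is invariant under the action of $O(3)$ on $\xi$, and hence depends only on $z$. The corresponding \emph{twisted equator} $M[\theta]$ is the image of
\[F:\sphere^n\to\sphere^{n+1},\qquad F(r,z)=(re^{i\theta(z)},z).\]
\end{definition}

The map $F$ is smooth and injective. It induces the metric $g_0+r^2d\theta^2$, where $g_0$ is the round metric of $\sphere^n$. Therefore $F$ is an embedding and
\begin{equation}\label{eq:area}
|M[\theta]|=\int_{\sphere^n}W,\qquad W:=\sqrt{1+\rho^2|\nabla\theta|^2}.
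\end{equation}

The operators $\nabla,\Delta,\dv$ refer to $\sphere^{n+2}$, and $\nabla_0,\Delta_0,\dv_0$ to $\sphere^n$. Let $\sphere^n_+$ be the open hemisphere $\{r>0\}$, with coordinates $(\rho,z)$. The set $\{\rho>0\}\subset\sphere^{n+2}$ is $\sphere^n_+\times\sphere^2$ with the metric $g_0+\rho^2g_{\sphere^2}$. For a twist function we have $\nabla\theta=\nabla_0\theta$, and we put
\[m:=\ip{\nabla\rho}{\nabla\theta}.\]
The Hessian $\nabla^2\theta$ is block diagonal. It equals $\nabla_0^2\theta$ along $\sphere^n_+$, and it has the double eigenvalue $m/\rho$ along $\sphere^2$. Hence
\begin{equation}\label{eq:hess}
\Delta\theta=\Delta_0\theta+\frac{2m}{\rho},\qquad|\nabla^2\theta|^2\geq\frac{2m^2}{\rho^2}.
\end{equation}

For any smooth function $\theta$ on $\sphere^{n+2}$, define
\begin{equation}\label{eq:Q}
\Q[\theta]:=W\dv\frac{\nabla\theta}{W}=a^{ij}\nabla_i\nabla_j\theta-\frac{|\nabla\theta|^2\ip{\nabla\theta}{\nabla\rho^2}}{2W^2},
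\end{equation}
where $a^{ij}=g^{ij}-\rho^2W^{-2}\nabla^i\theta\nabla^j\theta$. The coefficients are smooth functions of the point and of $\nabla\theta$, and the eigenvalues of $a^{ij}$ lie in $[W^{-2},1]$. Thus
\begin{equation}\label{eq:flow}
\partial_t\theta=\Q[\theta]
\end{equation}
is a quasilinear parabolic equation on a closed manifold, and the following standard facts apply \cite{Lie}.

Smooth initial data have a unique short-time solution. Smooth sub- and supersolutions obey the comparison principle, on $\sphere^{n+2}$ and on subdomains. If $|\nabla\theta|\le\Lambda$ on a time interval $[t_1,t_2)$, then the interior H\"older gradient estimate and the Schauder estimates \cite[Chapters XII and IV]{Lie} bound every derivative of $\theta$ on $[t_1+\tau,t_2)$ in terms of $n,\Lambda,\tau$ and the order of the derivative. In particular, a solution can be continued as long as its gradient stays bounded.

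By uniqueness, \eqref{eq:flow} preserves twist functions. It also preserves the property of being odd in $y$.

\section{Evolution equations}

\begin{lemma}\label{lem:equation}
Twisted equators $M[\theta(\cdot,t)]$ move by mean curvature flow if and only if $\theta$ solves \eqref{eq:flow}. Moreover, where $\rho>0$ and $\nabla\theta\ne0$, a twist function satisfies
\begin{equation}\label{eq:split}
\Q[\theta]=W^{-2}\Delta\theta+(1-W^{-2})\Big(\sum_{i=1}^{n-1}\nabla_0^2\theta(V_i,V_i)+\frac m\rho\Big),
\end{equation}
where $\{V_i\}$ is an orthonormal basis of the orthogonal complement of $\nabla\theta$ in $T\sphere^n$.
\end{lemma}
\begin{proof}
Write $w=\rho e^{i\alpha}$. On $\{w\neq0\}$ the metric of $\sphere^{n+1}$ is $g_0+\rho^2d\alpha^2$, and $M[\theta]$ consists of the graphs $\alpha=\theta$ and $\alpha=\theta+\pi$ over $\sphere^n_+$. For either graph,
\[\nu=\frac\rho W\left(\rho^{-2}\partial_\alpha-\nabla\theta\right),\qquad H=-\frac1\rho\dv_0\frac{\rho^2\nabla\theta}{W}=-\frac\rho W\Q[\theta].\]
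The normal velocity is $\ip{\partial_\alpha}{\nu}\partial_t\theta=\rho W^{-1}\partial_t\theta$. This proves the first claim where $w\neq0$, and hence everywhere by continuity.

Let $e=\nabla\theta/|\nabla\theta|$. Since $\rho^2|\nabla\theta|^2W^{-2}=1-W^{-2}$, formula \eqref{eq:Q} reads
\[\Q[\theta]=\Delta\theta-(1-W^{-2})\big(\nabla^2\theta(e,e)+m/\rho\big).\]
Now \eqref{eq:split} follows from \eqref{eq:hess}.
\end{proof}

\begin{lemma}\label{lem:grad}
Let the twist functions $\theta(\cdot,t)$ solve \eqref{eq:flow}, and let $p=|\nabla\theta|^2$. At a spatial maximum of $p$ we have
\[\partial_tp\leq-2np.\]
\end{lemma}
\begin{proof}
Put $q=\rho^2$ and $X=\nabla\theta$, so that $W^2=1+qp$ and
\[\partial_t\theta=\Delta\theta-E,\qquad E=\frac{q\,Xp+p\,Xq}{2W^2}.\]
The Ricci curvature of $\sphere^{n+2}$ is $n+1$, so Bochner's formula gives
\[\partial_tp=\Delta p-2|\nabla^2\theta|^2-2(n+1)p-2XE.\]
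At a spatial maximum, $\nabla p=0$, that is, $\nabla_XX=0$. There
\[2XE=\frac{q\nabla^2p(X,X)+p\nabla^2q(X,X)}{W^2}-\frac{p^2(Xq)^2}{W^4}.\]
Since $a^{ij}\nabla_i\nabla_jp\le0$, we obtain
\begin{equation}\label{eq:p}
\partial_tp\le-2|\nabla^2\theta|^2-2(n+1)p-\frac{p\nabla^2q(X,X)}{W^2}+\frac{p^2(Xq)^2}{W^4}.
\end{equation}
We have $\nabla^2q(X,X)=2|X_\xi|^2-2qp$, where $X_\xi$ is the $\RR^3$-component of $X$. If $\rho=0$, then $X_\xi=0$ by invariance, and the last two terms in \eqref{eq:p} vanish.

If $\rho>0$, then $X_\xi$ is parallel to $\xi$, so $|X_\xi|^2=m^2$ and $Xq=2\rho m$. Set $s=qp/W^2\in[0,1)$. By \eqref{eq:hess} and \eqref{eq:p},
\[\partial_tp\le\frac{m^2}{q}\left(-4-2s+4s^2\right)-2(n+1-s)p\le-2np.\qedhere\]
\end{proof}

The next formula will be used to construct barriers.

\begin{lemma}\label{lem:ansatz}
Let $\theta=ye^{f(\rho)}$, where $f$ is a smooth function of $\rho^2$. Where $y>0$, $\rho>0$ and $\nabla\theta\neq0$, there is $\sigma\in[0,1]$ such that
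\[\frac{\Q[\theta]}{\theta}=W^{-2}I+(1-W^{-2})J,\]
where, with primes denoting derivatives in $\rho$,
\begin{align*}
I&=(1-\rho^2)(f''+f'^2)+\frac{2f'}\rho-(n+4)\rho f'-(n+2),\\
J&=\sigma(f''-f'^2)+\frac{f'}\rho-n(1+\rho f').
\end{align*}
\end{lemma}
\begin{proof}
Regard $\theta$ as a function of $(\rho,z)\in\RR^{n+1}$. Its derivative along the position vector is $R=(1+\rho f')\theta$. For $V$ tangent to $\sphere^n$, with components $V_\rho$ and $V_y$, we have
\[\nabla_0^2\theta(V,V)=(f''+f'^2)\theta V_\rho^2+2f'e^fV_\rho V_y-R|V|^2,\qquad\frac m\rho=\frac{f'}\rho\theta-R.\]
Take the trace, using $|\nabla\rho|^2=1-\rho^2$ and $\ip{\nabla\rho}{\nabla y}=-\rho y$. Together with \eqref{eq:hess}, this gives $\Delta\theta=I\theta$.

If $V\perp\nabla\theta$, then $V_y=-yf'V_\rho$, and therefore
\[\nabla_0^2\theta(V,V)=(f''-f'^2)\theta V_\rho^2-R|V|^2.\]
So the last bracket in \eqref{eq:split} equals $J\theta$, with $\sigma=\sum_i(V_i)_\rho^2\le|\nabla\rho|^2\le1$.
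\end{proof}

\section{Gradient estimate and Backwards Convergence}

\subsection{Gradient estimate}
Let $\theta$ be the solution of \eqref{eq:flow} starting from a given twist function. By Lemma \ref{lem:grad} and the maximum principle, $e^{nt}\max|\nabla\theta|$ is non-increasing. Hence the solution exists for all time, and all its derivatives are bounded.

Constants solve \eqref{eq:flow}, so $\max\theta$ is non-increasing and $\min\theta$ is non-decreasing. Their difference is at most $\pi\max|\nabla\theta|$, which tends to zero. Thus $\theta$ converges to a constant, and the convergence is smooth by interpolation. In view of Lemma \ref{lem:equation}, the gradient estimate stated in the introduction is proved.

\subsection{Backwards convergence}
The function $e^{-nt}y$ is a good approximate solution wherever $W$ is large. This fails near $\{\rho=0\}$, where the error is as large as the time derivative itself. To see that the twist does not unwind from there, we need a correction concentrated near that set.

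\begin{lemma}\label{lem:barriers}
Let $\varepsilon=e^{t/2}$, and define
\[\theta^+=e^{-nt}y,\qquad\theta^-=ye^f,\qquad f=-nt-2(n+7)\varepsilon+\frac{2\varepsilon}5\log(\varepsilon+\rho^2).\]
There is $t_0=t_0(n)<0$ such that on $\{y\ge0\}\times(-\infty,t_0]$ we have
\[\theta^-\le\theta^+,\qquad\partial_t\theta^+\ge\Q[\theta^+],\qquad\partial_t\theta^-\le\Q[\theta^-].\]
\end{lemma}
\begin{proof}
Both functions are smooth, so we may assume $y>0$ and $\rho>0$. Lemma \ref{lem:ansatz} gives $\Q[\theta^+]=-(n+2W^{-2})\theta^+\le\partial_t\theta^+$.

For $t\le0$ we have
\begin{equation}\label{eq:f}
-\Big(2(n+7)+\frac{|t|}5\Big)\varepsilon\le f+nt\le0.
\end{equation}
In particular $\theta^-\le\theta^+$. Choose $t_0$ so that $e^f\geq\frac12e^{-nt}$ and $\varepsilon\le1/16200$ for $t\le t_0$. With $k=\varepsilon/(\varepsilon+\rho^2)\in(0,1]$, we compute
\[f'=\tfrac45k\rho,\qquad f''=\tfrac45k(2k-1).\]
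Since $k\rho^2\le\varepsilon$, each of $\rho f'$, $f'^2$ and $\rho^2|f''|$ is at most $\varepsilon$. Also $\sigma f''+f'/\rho\ge0$ for every $\sigma\in[0,1]$. Hence
\begin{equation}\label{eq:IJ}
J\ge-n-(n+1)\varepsilon,\qquad I\ge-n-(n+5)\varepsilon-\Big(2-\tfrac45k(2k+1)\Big).
\end{equation}
The field $\rho\partial_y-y\partial_\rho$ is tangent to $\sphere^n$ and has length at most one. Differentiating $\theta^-$ along it, we find
\begin{equation}\label{eq:steep}
|\nabla\theta^-|\ge\rho e^f\big(1-\tfrac45ky^2\big)\ge\tfrac15\rho e^f>0,
\end{equation}
so Lemma \ref{lem:ansatz} applies.

If $\rho^2\le\varepsilon/9$, then $k\ge9/10$, and the last bracket in \eqref{eq:IJ} is negative. If $\rho^2\ge\varepsilon/9$, then the bracket is at most $2$, while \eqref{eq:steep} gives
\[W\ge\tfrac15\rho^2e^f\ge\frac{\varepsilon e^{-nt}}{90}\ge\frac1{90\varepsilon},\qquad\text{so that}\qquad2W^{-2}\le\varepsilon.\]
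In both cases $\Q[\theta^-]/\theta^-\ge-n-(n+6)\varepsilon$. On the other hand,
\[\frac{\partial_t\theta^-}{\theta^-}=-n-(n+7)\varepsilon+\frac\varepsilon5\big(\log(\varepsilon+\rho^2)+k\big)\le-n-(n+6)\varepsilon.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:ancient}
There is a solution $\theta$ of \eqref{eq:flow} on $\sphere^{n+2}\times\RR$, consisting of twist functions odd in $y$, such that $|\nabla\theta|\le e^{-nt}$ and
\begin{equation}\label{eq:asym}
\big(1-C|t|e^{t/2}\big)e^{-nt}y\le\theta\le e^{-nt}y\qquad\text{for }y\ge0,\ t\le t_0,
\end{equation}
where $C=C(n)$. It is the only ancient solution that is odd in $y$ and satisfies $e^{nt}\theta/y\to1$ uniformly on $\{y>0\}$ as $t\to-\infty$.
\end{proposition}
\begin{proof}
For integers $j>|t_0|$, let $\theta_j$ be the solution with $\theta_j(\cdot,-j)=e^{nj}y$. By the gradient estimate it exists on $[-j,\infty)$ and satisfies $|\nabla\theta_j|\le e^{-nt}$. It is odd in $y$, so $\theta_j=\theta^\pm=0$ on $\{y=0\}$. Lemma \ref{lem:barriers} and the comparison principle yield
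\[\theta^-\le\theta_j\le\theta^+\qquad\text{on }\{y\ge0\}\times[-j,t_0].\]
On each compact time interval, $\theta_j$ and all its derivatives are bounded independently of large $j$. A subsequence therefore converges smoothly to a solution $\theta$ defined for all $t\in\RR$. The bounds pass to the limit, and \eqref{eq:f} gives \eqref{eq:asym}.

Let $\tilde\theta$ be another solution as in the last claim, and let $\tau>0$. For all sufficiently negative $t$,
\[\theta(\cdot,t+\tau)\le\tilde\theta(\cdot,t)\le\theta(\cdot,t-\tau)\qquad\text{on }\{y\ge0\}.\]
By comparison this holds for all $t$. Letting $\tau\to0$ gives $\tilde\theta=\theta$.
\end{proof}

We can now prove the first theorem of the introduction.

\begin{theorem}
Let $\theta$ be as in Proposition \ref{prop:ancient}, and let $M_t=M[\theta(\cdot,t)]$. Then $M_t$ is a solution of the mean curvature flow by embedded spheres. It converges to $\sphere^{n+1}$ in the Hausdorff distance as $t\to-\infty$, its area is comparable to $e^{-nt}$ for $t\le0$, and it converges smoothly to an equator as $t\to\infty$.
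\end{theorem}
\begin{proof}
The first and last claims follow from Lemma \ref{lem:equation} and the gradient estimate. By \eqref{eq:asym} and oddness, $e^{nt}\theta\to y$ uniformly as $t\to-\infty$.

Fix $\eta>0$. By compactness there is $c_\eta>0$ such that $y$ oscillates by at least $c_\eta$ on every ball of radius $\eta$ in the closed hemisphere $\overline{\sphere^n_+}$. Hence, for all sufficiently negative $t$, the function $\theta(\cdot,t)$ oscillates by more than $2\pi$ on each of these balls.

Let $(\rho e^{i\alpha},z)$ be any point of $\sphere^{n+1}$. Since the balls are connected, there is $(\rho',z')\in\overline{\sphere^n_+}$ within distance $\eta$ of $(\rho,z)$ with $\theta(z',t)\equiv\alpha$ modulo $2\pi$. The point $(\rho'e^{i\alpha},z')$ lies on $M_t$, and it is within distance $\eta$ of the given point. This proves the Hausdorff convergence.

Finally, \eqref{eq:area} and $|\nabla\theta|\le e^{-nt}$ give $|M_t|\le|\sphere^n|(1+e^{-nt})$. For the lower bound we use $W\ge r^2\ip{\nabla\theta}{\nabla y}$ and $\dv_0(r^2\nabla y)=-(n+2)r^2y$ to obtain
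\[e^{nt}|M_t|\ge(n+2)\int_{\sphere^n}r^2y\,e^{nt}\theta\longrightarrow(n+2)\int_{\sphere^n}r^2y^2>0\qquad\text{as }t\to-\infty.\qedhere\]
\end{proof}

\section{Ancient Solutions on the two-sphere}

In this section $n=1$, so $z=y\in[-1,1]$ and $\rho^2=1-y^2$. We begin with the observation behind the lower bound for the length. Let $\kappa$ denote the geodesic curvature.

\begin{lemma}\label{lem:gap}
There is $\delta>0$ such that every smooth, closed, embedded curve $\Gamma\subset\sphere^2$ with $|\Gamma|\ge3\pi$ satisfies $\int_\Gamma\kappa^2\ge\delta$.
\end{lemma}
\begin{proof}
Suppose that $\Gamma_j$ are such curves with $\int\kappa^2\to0$. A unit speed parametrization $\gamma:\RR\to\Gamma_j$ satisfies $\gamma''+\gamma=\kappa\,\gamma\times\gamma'$. So for any choice of base points, a subsequence of the parametrizations converges in $C^1_{\mathrm{loc}}$ to a great circle.

Pass to a subsequence for which one choice of base points gives a limit $E$. Any other choice must give $E$ as well. Indeed, distinct great circles cross transversally, and this would force a self-intersection of $\Gamma_j$ for large $j$.

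Hence the points and tangent lines of $\Gamma_j$ approach those of $E$ uniformly. For large $j$ the nearest point projection $\Gamma_j\to E$ is then a covering map. Its degree is $\pm1$, because $\Gamma_j$ is an embedded circle in an annulus around $E$. Therefore $|\Gamma_j|\to2\pi$, a contradiction.
\end{proof}

For the construction we use two forms of the operator $\Q$. With primes now denoting derivatives in $y$, and with $y=\sin\varphi$, formula \eqref{eq:split} becomes
\begin{equation}\label{eq:Q1}
\Q[\theta]=-y\theta'+\frac{(\rho^2\theta')'}{W^2}=\frac{\theta_{\varphi\varphi}}{W^2}-(1+W^{-2})\tan\varphi\;\theta_\varphi,
\end{equation}
where $W^2=1+\rho^4\theta'^2=1+\cos^2\varphi\;\theta_\varphi^2$.

Let $\omega_0=10^{-4}$, and let $\mu$ be a finite Borel measure on $(0,\omega_0]$. Define
\[Y(\alpha,t)=Y_\mu(\alpha,t)=e^t\alpha+\int e^{(1+\omega^2)t}\,\frac{\sinh\omega\alpha}{\omega}\,d\mu(\omega).\]
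This function solves $Y_t=Y_{\alpha\alpha}+Y$, which is the linearization of the flow at the equator $\{y=0\}$. For each $t$ it is an odd diffeomorphism of $\RR$. With $C_0=1+\mu((0,\omega_0])$, we have for $\alpha\ge0$ and $t\le0$
\begin{equation}\label{eq:Y}
0\le Y_{\alpha\alpha}\le\min\{\omega_0^2Y,\ \omega_0Y_\alpha\},\qquad e^t\le Y_\alpha\le\omega_0Y+C_0e^t.
\end{equation}

\begin{proposition}\label{prop:measure}
There is a solution $\theta_\mu$ of \eqref{eq:flow}, defined for all $t\in\RR$, that is odd and non-decreasing in $y$. For some $K>0$ and $t_1<0$ with $Ke^{2t_1}\le\frac12$, it satisfies
\begin{equation}\label{eq:sandwich}
(1-Ke^{2t})\Big(y-\frac{y^3}3\Big)\le Y\big(\theta_\mu(y,t),t\big)\le y\qquad\text{for }0\le y\le1,\ t\le t_1.
\end{equation}
\end{proposition}
\begin{proof}
Given a smooth function $\Psi(y,t)$, define twist functions $\Theta$ by $Y(\Theta,t)=\Psi$. Put
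\[P=Y_\alpha(\Theta,t),\qquad B=Y_{\alpha\alpha}(\Theta,t),\qquad D=P^2+\rho^4\Psi'^2.\]
Then
\[\Theta'=\frac{\Psi'}P,\qquad\Theta''=\frac{\Psi''}P-\frac{B\Psi'^2}{P^3},\qquad\partial_t\Theta=\frac{\partial_t\Psi-\Psi-B}P,\qquad W^2=\frac D{P^2}.\]
By \eqref{eq:Q1}, the quantity $Z:=DP(\Q[\Theta]-\partial_t\Theta)$ is given by
\begin{equation}\label{eq:Z}
Z=(\Psi-y\Psi'-\partial_t\Psi)D+P^2(\rho^2\Psi')'+B(P^2-y^2\rho^2\Psi'^2).
\end{equation}

We work on $0\le y\le1$. For $\Psi=y$ and $t\le0$, \eqref{eq:Y} gives $Z\le P^2(B-2y)\le0$. So the corresponding function $\Theta^+$ is a supersolution.

Next set $c_0=\frac14\cdot20^{-4}$, $K=6C_0^2/c_0$ and $a(t)=1-Ke^{2t}$, and define $t_1$ by $a(t_1)=\frac12$. For $t\le t_1$ take $\Psi=a(t)(y-y^3/3)\le y$, and call the corresponding function $\Theta^-$. Then $\Theta^-\le\Theta^+$ and $D=P^2+a^2\rho^8$, and \eqref{eq:Z} gives
\[Z\ge\tfrac23\big(ay^3+2Ke^{2t}y\big)D-4ay\rho^2P^2-Ba^2y^2\rho^6.\]
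If $\rho^2\le1/20$, then $4\rho^2\le y^2/4$. Moreover $Ba\rho^4\le\omega_0Pa\rho^4\le\omega_0D/2$, and $\rho^2/2\le y$. Hence
\[Z\ge\big(\tfrac23-\tfrac14-\omega_0\big)ay^3D\ge0.\]
If $\rho^2\ge1/20$, then $D\ge c_0$. By \eqref{eq:Y}, $B\le\omega_0^2y$ and $P^2\le2\omega_0^2y^2+2C_0^2e^{2t}$. Hence
\[Z\ge\Big(\frac{c_0}3-9\omega_0^2\Big)y^3+\Big(\frac43c_0K-8C_0^2\Big)e^{2t}y\ge0.\]
So $\Theta^-$ is a subsolution.

For $j>|t_1|$, let $\theta_j$ be the solution of \eqref{eq:flow} with $\theta_j(\cdot,-j)=\Theta^+(\cdot,-j)$. These initial data are odd and increasing in $y$. Their gradient is at most $e^j$, because $Y_\alpha\ge e^t$. So $|\nabla\theta_j|\le e^{-t}$ by the gradient estimate, and $\Theta^-\le\theta_j\le\Theta^+$ on $[0,1]\times[-j,t_1]$ by comparison. As in Proposition \ref{prop:ancient}, a subsequence converges smoothly to a solution $\theta_\mu$, which satisfies \eqref{eq:sandwich}.

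It remains to check monotonicity. The function $v=\partial_\varphi\theta_j$ is initially non-negative and vanishes at $\varphi=\pm\pi/2$. Differentiating \eqref{eq:Q1}, we find that at a negative spatial minimum of $v$,
\[\partial_tv\ge-\Big(\frac{1+W^{-2}}{\cos^2\varphi}+\frac{2v^2\sin^2\varphi}{W^4}\Big)v>0.\]
Therefore $v$ stays non-negative.
\end{proof}

The last theorem of the introduction is contained in the following statement.

\begin{theorem}
A closed, embedded ancient solution $\Gamma_t$ on $\sphere^2$ is an equator or a shrinking circle, unless $\liminf_{t\to-\infty}|\Gamma_t|/|t|\ge\delta$. For $\mu\neq0$, the solutions $\Gamma^\mu_t=M[\theta_\mu(\cdot,t)]$ are neither equators nor shrinking circles, and $|\Gamma_t^\mu|=O(|t|)$ as $t\to-\infty$. If $\Gamma^{\mu'}_t=R\,\Gamma^\mu_{t+\tau}$ for all $t$, for some isometry $R$ and some $\tau\in\RR$, then $\mu=\mu'$.
\end{theorem}
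\begin{proof}
By \cite[Corollary 1.3]{CM}, a closed, embedded ancient solution on $\sphere^2$ of bounded length is an equator or a shrinking circle. If the length is unbounded, then it exceeds $3\pi$ for all sufficiently negative $t$, since it is non-increasing. For those $t$, Lemma \ref{lem:gap} gives $\frac d{dt}|\Gamma_t|=-\int\kappa^2\le-\delta$. This proves the first claim.

Since $\theta_\mu$ is odd and monotone in $y$, \eqref{eq:area} gives $|\Gamma^\mu_t|\le2\pi+4\theta_\mu(1,t)$. If $\mu\ne0$, choose $\omega_1>0$ with $\mu([\omega_1,\omega_0])>0$. Then, for $\alpha\geq0$ and $t\le0$,
\[Y(\alpha,t)\ge\omega_0^{-1}\mu([\omega_1,\omega_0])\,e^{2t}\sinh\omega_1\alpha.\]
As $Y(\theta_\mu(1,t),t)\le1$, it follows that $\theta_\mu(1,t)=O(|t|)$, and hence $|\Gamma^\mu_t|=O(|t|)$.

Fix $\alpha>0$. As $t\to-\infty$ we have $Y(\alpha,t)=O(e^t)$, while $Y(\theta_\mu(1,t),t)\ge\frac13$. So for all sufficiently negative $t$ there is $y(t)\in(0,1)$ with $\theta_\mu(y(t),t)=\alpha$. By \eqref{eq:sandwich}, $y(t)\le3Y(\alpha,t)$, and then
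\begin{equation}\label{eq:height}
y(t)=Y_\mu(\alpha,t)+O(e^{3t}).
\end{equation}
Since $\alpha$ is arbitrary, $\Gamma^\mu_t$ winds more and more often along the equator $E=\{y=0\}$ as $t\to-\infty$. The number of its intersections with any other great circle therefore tends to infinity. In particular, $\Gamma_t^\mu$ is not an equator or a shrinking circle. It meets $E$ itself only in the two points $(\pm1,0)$.

Now suppose that $\Gamma^{\mu'}_t=R\,\Gamma^\mu_{t+\tau}$. By the previous paragraph, $R$ preserves $E$ and the pair $(\pm1,0)$. So $R$ is a composition of the reflections $w\mapsto-w$, $w\mapsto\bar w$ and $y\mapsto-y$. Each of these takes $M[\theta]$ to $M[\pm\theta]$ when $\theta$ is odd. Two twist functions that define the same curve differ by a constant. As $\theta_\mu$ and $\theta_{\mu'}$ vanish at $y=0$ and are non-decreasing, we conclude that $\theta_{\mu'}(\cdot,t)=\theta_\mu(\cdot,t+\tau)$. By \eqref{eq:height},
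\[Y_{\mu'}(1,t)=Y_\mu(1,t+\tau)+O(e^{3t}).\]
Dividing by $e^t$ and letting $t\to-\infty$ gives $\tau=0$. Thus
\[h(t):=\int e^{\omega^2t}\,d\beta(\omega)=O(e^{2t}),\qquad d\beta:=\frac{\sinh\omega}\omega\,d(\mu-\mu').\]
For $\operatorname{Re}\lambda<0$ we have
\[\int_{-\infty}^0e^{-\lambda t}h(t)\,dt=\int\frac{d\beta(\omega)}{\omega^2-\lambda}.\]
The left side is holomorphic for $\operatorname{Re}\lambda<2$. The right side is holomorphic outside $[0,\omega_0^2]$ and tends to zero at infinity. Together they define an entire function, which vanishes by Liouville's theorem. Expanding at infinity shows that $\int\omega^{2l}d\beta=0$ for all $l\ge0$. By the Weierstrass approximation theorem $\beta=0$, that is, $\mu=\mu'$.
\end{proof}

\end{document}
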